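\documentclass[oneside, 12pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{emp}[theorem]{\kern -4pt}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\ol}{\overline}

\begin{document}

\begin{abstract}
Lang and Tate asked in 1958 whether a torsor under an abelian variety always has a
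closed point whose degree equals its index. We show that it need not, and we
determine how far the equality can fail. Over every number field, any two integers
$\delta\ge 2$ and $\nu\in\delta\Z_{>0}$ occur as the index and the least degree of
a closed point of such a torsor. The equality holds in dimension $1$. It fails in
dimension $2$ over $\Q((t))$, and in dimension $3$ over $\Q$.

We also characterize the semigroups formed by the degrees of the effective
$0$-cycles on torsors in characteristic $0$. Each of them occurs over $\Q(t)$, and
for an everywhere locally trivial torsor over $\C(t)$. The main tool is a
construction which attaches to a finite \'etale scheme $Z$ over a complete
discretely valued field a torsor having the same index as $Z$ over every finite
extension.

\vspace*{.3cm}
\noindent
\begin{tiny}KEYWORDS. \end{tiny} Index of a variety, period, torsor, abelian
variety, splitting field, $0$-cycles, Tate curve.

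\vspace*{.3cm}
\noindent
\begin{tiny}MATHEMATICS SUBJECT CLASSIFICATION: 11G10, 14C25, 14G05, 14G20, 14K15
\end{tiny}
\end{abstract}

\title[The least degree of a point on a torsor]
{The least degree of a point on a torsor under an abelian variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

Two integers measure how far a variety $X$ over a field $K$ is from having a
rational point. One is the least degree $\nu(X/K)$ of a closed point of $X$. The
other is the {\it index} $\delta(X/K)$, the greatest common divisor of the degrees
of all the closed points. The second divides the first.

Suppose that $X$ is a torsor under an abelian variety $A$. Then $\delta(X/K)=1$
forces $\nu(X/K)=1$. When $\dim A=1$, the Riemann-Roch theorem gives
$\nu(X/K)=\delta(X/K)$ in all cases. Lang and Tate asked whether this equality holds
for every $A$ (\cite{LT}, page 670). Clark singles out their question as an
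important open problem (\cite{Cla}, 2.3), and Gabber, Liu and Lorenzini return to it
in \cite{GLL}, 8.9.

The equality is known when $K$ is $p$-adic and $A$ is uniformized by a split torus
(\cite{Ger}; see \cite{Cla}, 3.1). It is also known when $A$ has good reduction over
a Henselian discretely valued field whose residue field is perfect and has trivial
Weil-Ch\^atelet groups (\cite{GLL}, 8.10). In general the answer is negative, and
the two relations noted above are the only ones between $\delta$ and $\nu$.

\medskip
\noindent{\bf Theorem \ref{pairs}} (for number fields). {\em Let $K$ be a number
field. Let $\delta\ge2$ be an integer, and let $\nu$ be a positive multiple of
$\delta$. Then there is a torsor $X$ under an abelian variety over $K$ with
$\delta(X/K)=\delta$ and $\nu(X/K)=\nu$.}
\medskip

The torsor can be chosen of period $\delta$, and of the form $\Pic^1_C$ for a curve
$C$. The same statement holds over local fields and global function fields when the
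residue characteristic divides $\delta$. These torsors have large dimension, but
the failure begins in the first dimension where it can.

\medskip
\noindent{\bf Theorems \ref{threefold} and \ref{surface}.} {\em
\begin{enumerate}[\rm (a)]
\item There is a torsor $X$ under an abelian threefold over $\Q$ with
$\delta(X/\Q)=2$ and $\nu(X/\Q)=4$.
\item There is a torsor $X$ under an abelian surface over $K=\Q((t))$ with
$\delta(X/K)=3$ and $\nu(X/K)=6$.
\end{enumerate}}
\medskip

Theorem \ref{pairs} comes from a more general statement on splitting fields.
Suppose that a torsor $X$ has points over the separable extensions $K_1,\dots,K_r$
of $K$, and let $Z:=\Spec(K_1\times\dots\times K_r)$. Then $X$ has a point over
every field $L$ such that $Z_L$ has index $1$. Over a complete discretely valued
field, no other finite extension is forced to split $X$.

\medskip
\noindent{\bf Theorem \ref{universal}.} {\em Let $K$ be a field with a discrete
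valuation, and let $F$ be its completion. Let $Z$ be a non-empty finite \'etale
$K$-scheme. Then there are a torsor $X$ under an abelian variety over $K$ and a
$K$-morphism $Z\to X$ such that, for every finite extension $L/F$, the period and
the index of $X_L$ are both equal to $\delta(Z_L/L)$.}
\medskip

Theorem \ref{universal-C} is an analogue over $\C(t)$ which involves no completion.
The two theorems let us describe all the possibilities for the semigroup $\cS(X/K)$
of the degrees of the non-zero effective $0$-cycles on $X$. Consider the following
condition on a set $S$ of positive integers.

\medskip
\noindent (M) {\em Let $n_1,\dots,n_r\in S$. Write $n_i=a_{i1}+\dots+a_{is_i}$, with
positive integers $a_{ij}$ such that $\gcd_{i,j}(a_{ij})=1$. Then
$$\prod_{i=1}^r \frac{n_i!}{a_{i1}!\cdots a_{is_i}!}\ \in\ S.$$}

\noindent{\bf Theorem \ref{semigroup}.} {\em Let $S$ be a non-empty set of positive
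integers, closed under addition. The following are equivalent.
\begin{enumerate}[\rm (a)]
\item $S=\cS(X/K)$ for a torsor $X$ under an abelian variety over some field $K$ of
characteristic $0$.
\item $S$ satisfies {\rm (M)}.
\item For every finitely generated field $K$ of positive transcendence degree over
$\Q$, there is such a torsor $X/K$ with $\cS(X/K)=S$.
\item There is such a torsor $X/\C(t)$, with a point over every completion of
$\C(t)$, such that $\cS(X/\C(t))=S$.
\end{enumerate}}
\medskip

The closest earlier work is that of Gordon-Sarney and Suresh \cite{GS} on Totaro's
question \cite{Tot}, which is the analogous question for linear algebraic groups.
They construct torsors under tori and under semisimple groups which have a
$0$-cycle of degree $2$ and no point of degree at most $2$. Their method rests on
Weil restrictions of central simple algebras. Two of their ideas reappear below:
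a count of the characters of order $p$ that a local extension can kill
(\ref{local}), and the use of a complete field with a global residue field
(\ref{surface}). The use of analytic uniformization to study splitting fields of
torsors is due to Gerritzen \cite{Ger}. For degrees of points on arbitrary
varieties over Henselian fields, see \cite{GLL} and \cite{CV}.

Our arguments are elementary, and their scope is limited to the degrees of points
on torsors. They say nothing about the algorithmic question on the index raised in
\cite{GLL}, or about computing the index without a regular model. The question of
Lang and Tate also remains open for abelian surfaces over local and global fields,
and for everywhere locally trivial torsors over global fields.

\tableofcontents

\begin{section}{Splitting fields of a torsor}

For a field $L$, we write $\ol L$ for an algebraic closure and set
$G_L:=\Aut(\ol L/L)$. From now on, a {\it torsor} is a torsor under an abelian
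variety.

\begin{emp}\label{basic}
Let $X/K$ be a torsor under $A$. An extension $L/K$ {\it splits} $X$ if
$X(L)\ne\emptyset$. The {\it period} $\per(X/K)$ is the order of the class of $X$ in
$H^1(K,A)$. The period divides the index (\cite{LT}, Proposition 5). Hence $L$
splits $X$ if and only if $\delta(X_L/L)=1$.
\end{emp}

\begin{emp}\label{etale}
Let $Z$ be a non-empty finite \'etale $K$-scheme, with set of geometric points
$\Omega$. For any extension $L/K$, a $0$-cycle on $Z_L$ is the same thing as a
$G_L$-invariant function $\zeta:\Omega\to\Z$, and its degree is $\sum_z\zeta(z)$.
Thus $\delta(Z_L/L)$ is the greatest common divisor of the sizes of the orbits of
$G_L$ on $\Omega$.

A $K$-morphism $Z\to X$ exists if and only if every residue field of $Z$ splits
$X$. When one exists, pushing forward $0$-cycles shows that
\begin{equation}\label{divides}
\per(X_L/L)\ \mid\ \delta(X_L/L)\ \mid\ \delta(Z_L/L)
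\end{equation}
for every $L/K$. In particular, $L$ splits $X$ as soon as $\delta(Z_L/L)=1$.
\end{emp}

\begin{emp}\label{tate}
We recall Tate's uniformization \cite{Tate}. Let $F$ be complete for a discrete
valuation $v$, and extend $v$ to $\ol F$. For $q\in F^*$ with $v(q)>0$, there is an
elliptic curve $E_q/F$ with a $G_F$-equivariant isomorphism
$E_q(\ol F)\simeq \ol F^*/q^{\Z}$. It restricts to $E_q(L)\simeq L^*/q^{\Z}$ for
every finite extension $L/F$. The points of $E_q(F)$ with non-singular reduction
are the classes of the units.

Every elliptic curve over $F$ with split multiplicative reduction is isomorphic to
a unique $E_q$. Its parameter $q=j^{-1}+744j^{-2}+\cdots$ is a power series in
$j^{-1}$ with integer coefficients.

Writing $[u]$ for the class of $u\in\ol F^*$, we obtain a homomorphism
$$\lambda_E: E_q(\ol F)\longrightarrow \Q/\Z,\qquad [u]\longmapsto v(u)/v(q).$$
It is {\it invariant} under $G_F$, that is, $\lambda_E(gx)=\lambda_E(x)$ for all
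$g\in G_F$.
\end{emp}

\end{section}

\begin{section}{The torsor attached to a finite \'etale scheme}

\begin{emp}\label{construction}
Let $K$ be any field. Let $Z$ and $\Omega$ be as in \ref{etale}, and let
$n:=\delta(Z/K)$. Fix a $0$-cycle $w:\Omega\to\Z$ on $Z$ of degree $n$. Let $B/K$ be
an abelian variety, and let $b\in B(K)$ be a point of order $n$.

For an abelian group $M$, define $\partial: M^{\Omega\times\Omega}\to M^{\Omega}$ by
$$(\partial x)(z):=\sum_{z'\in\Omega}\bigl(x(z,z')-x(z',z)\bigr).$$
When $M=\Z$, the image of $\partial$ is the group of functions with sum $0$. The
kernel and the image of $\partial$ are then direct summands of
$\Z^{\Omega\times\Omega}$ and $\Z^\Omega$.

The same formula is compatible with the action of $G_K$. It therefore defines a
homomorphism of Weil restrictions
$$\partial:\Res_{Z\times Z/K}B\longrightarrow \Res_{Z/K}B.$$
By the case $M=\Z$, its kernel $A$ is an abelian variety, and its image $I$ is the
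kernel of the sum map $\Res_{Z/K}B\to B$.

The function $y(z):=w(z)b$ has sum $nb=0$, so it is a point of $I(K)$. For
$m\ge 1$, let
$$X_m:=\partial^{-1}(my),\qquad X:=X_1.$$
These are torsors under $A$. The class of $X_m$ is the image of $my$ under the
connecting homomorphism $I(K)\to H^1(K,A)$. It is thus $m$ times the class of $X$.
\end{emp}

\begin{proposition}\label{key}
Keep the notation of {\rm \ref{construction}}, and let $L/K$ be any extension.
\begin{enumerate}[\rm (1)]
\item If $\delta(Z_L/L)$ divides $m$, then $X_m(L)\ne\emptyset$. In particular,
there is a $K$-morphism $Z\to X$.
\item Let $L'/L$ be the smallest Galois extension over which $Z_L$ is a disjoint
union of rational points. Suppose that there is a $\Gal(L'/L)$-invariant
homomorphism $\lambda:B(L')\to\Q/\Z$ with $\lambda(b)=1/n$. Then
$$\per(X_L/L)=\delta(X_L/L)=\delta(Z_L/L).$$
\end{enumerate}
\end{proposition}

\proof
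A point of $X_m(L)$ is a $\Gal(L'/L)$-equivariant map
$x:\Omega\times\Omega\to B(L')$ such that $\partial x=my$.

(1) Let $\zeta$ be a $0$-cycle of degree $m$ on $Z_L$, and set
$x(z,z'):=w(z)\zeta(z')b$. This map is equivariant. Since $nb=0$, we have
$$(\partial x)(z)=\bigl(m\,w(z)-n\,\zeta(z)\bigr)b=m\,y(z).$$
So $x\in X_m(L)$. Taking $m=1$, and for $L$ a residue field of $Z$, we obtain the
last assertion.

(2) Let $m:=\per(X_L/L)$, and choose $x\in X_m(L)$. The function $\lambda\circ x$ is
invariant under $\Gal(L'/L)$. Lift it to the function
$\xi:\Omega\times\Omega\to\Q$ with values in $[0,1)$, which is again invariant.

Applying $\lambda$ to the equality $\partial x=my$ shows that
$$\zeta:=\frac mn\,w-\partial\xi$$
takes its values in $\Z$. The function $\zeta$ is invariant, and its sum is $m$
because $\partial\xi$ has sum $0$. It is thus a $0$-cycle of degree $m$ on $Z_L$,
and $\delta(Z_L/L)$ divides $m$. We conclude using (1) and \eqref{divides}.
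\qed

\medskip
It remains to find pairs $(B,b)$ for which $\lambda$ exists.

\begin{lemma}\label{auxiliary}
Let $K$ be a field with a discrete valuation, let $F$ be its completion, and let
$n\ge1$. Then there are an abelian variety $B/K$, a point $b\in B(K)$ of order $n$,
and a $G_F$-invariant homomorphism $\lambda:B(\ol F)\to\Q/\Z$ with $\lambda(b)=1/n$.
\end{lemma}

\proof
Let $\pi\in K$ be a uniformizer, let $N$ be a positive multiple of $n$, and set
$t:=\pi^N$. The curve
$$E:\ y^2+xy=x^3-t$$
has $j^{-1}=t-432t^2$ and split multiplicative reduction. Its Tate parameter is
$q=t\,u(t)$, for a power series $u(T)\in 1+T\Z[[T]]$ which does not depend on $N$.

We claim that $q$ is an $n$-th power in $F$ when $N$ is large. In characteristic
$0$, every unit close enough to $1$ is an $n$-th power, and the claim follows. In
characteristic $p$, write $n=p^an'$ with $p\nmid n'$. Then
$u(t)=u(\pi^{N/p^a})^{p^a}$, and $u(\pi^{N/p^a})$ is an $n'$-th power by Hensel's
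Lemma. So in this case $q$ is an $n$-th power in the subfield $\F_p((\pi))$ of $F$.

Write $q=r^n$, with $r\in\F_p((\pi))$ in characteristic $p$. The point
$b':=[r]\in E(F)$ has order $n$, and $\lambda_E(b')=1/n$. Let $K'\subseteq F$ be the
finite extension of $K$ generated by the coordinates of $b'$. It is separable over
$K$. Indeed, in characteristic $p$ these coordinates are algebraic over $\F_p(\pi)$
and lie in $\F_p((\pi))$, which is a separable extension of $\F_p(\pi)$.

Let $B:=\Res_{K'/K}E_{K'}$, and let $b\in B(K)=E(K')$ correspond to $b'$. The
inclusion $K'\subseteq F$ gives a projection $B_F\to E_F$ which sends $b$ to $b'$.
Its composition with $\lambda_E$ is the required $\lambda$.
\qed

\begin{theorem}\label{universal}
Let $K$ be a field with a discrete valuation, and let $F$ be its completion. Let
$Z$ be a non-empty finite \'etale $K$-scheme. Then there are a torsor $X/K$ and a
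$K$-morphism $Z\to X$ such that
$$\per(X_L/L)=\delta(X_L/L)=\delta(Z_L/L)$$
for every finite extension $L/F$. In particular, such an $L$ splits $X$ if and only
if $\delta(Z_L/L)=1$.
\end{theorem}

\proof
Apply Proposition \ref{key} to the pair $(B,b)$ of Lemma \ref{auxiliary}, with
$n=\delta(Z/K)$.
\qed

\medskip
For our second source of pairs $(B,b)$ we use a theorem of Voisin (\cite{Voi},
Theorem 0.1). Given $e\ge1$, a very general complex abelian variety of large enough
dimension contains no irreducible curve whose normalization has gonality at most
$e$.

\begin{theorem}\label{universal-C}
Let $K:=\C(t)$, let $Z$ be a non-empty finite \'etale $K$-scheme, and let $N\ge1$.
Then there are a torsor $X/K$ and a $K$-morphism $Z\to X$ such that
$$\per(X_L/L)=\delta(X_L/L)=\delta(Z_L/L)$$
for every extension $L/K$ of degree at most $N$.
\end{theorem}

\proof
Let $d$ be the degree of $Z$, and let $n:=\delta(Z/K)$. Choose a non-zero complex
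abelian variety $B_0$ as in Voisin's theorem, with $e:=N\cdot d!$. Let
$b\in B_0(\C)$ have order $n$. Since $\Q/\Z$ is divisible, there is a homomorphism
$\lambda:B_0(\C)\to\Q/\Z$ with $\lambda(b)=1/n$. Let $B:=B_0\times_\C K$.

Suppose that $[L:K]\le N$, and let $L'$ be as in \ref{key}(2). Then $[L':K]\le e$,
so $L'$ is the function field of a smooth projective curve of gonality at most $e$.
The normalization of any curve that it dominates also has gonality at most $e$.
Hence $B(L')=B_0(\C)$. The group $\Gal(L'/L)$ acts trivially on $B_0(\C)$, and
Proposition \ref{key} applies.
\qed

\begin{corollary}\label{jacobian}
In Theorems {\rm \ref{universal}} and {\rm \ref{universal-C}}, one can take
$X=\Pic^1_C$ for a smooth projective geometrically connected curve $C/K$.
\end{corollary}

\proof
Start with $Z\to X$ as in either theorem. The image of $Z$ is a finite \'etale
closed subscheme of $X$, and $K$ is infinite. By Bertini's theorem \cite{AK}, this
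image lies on a smooth geometrically connected closed curve $C\subseteq X$.

The universal property of the Albanese torsor gives morphisms
$Z\to C\to \Pic^1_C\to X$. The last one is equivariant for a homomorphism
$\Pic^0_C\to A$. So over any extension $L$, the period of $X_L$ divides that of
$(\Pic^1_C)_L$. We conclude by applying \eqref{divides} to $Z\to\Pic^1_C$.
\qed

\end{section}

\begin{section}{Index and least degree over local and global fields}

A {\it local field} is here a complete discretely valued field with finite residue
field.

\begin{lemma}\label{local}
Let $F$ be a local field of residue characteristic $p$, and let $f\ge1$. There is a
separable extension $F'/F$ of degree $pf$ with the following property. If $L/F$ is
finite and some factor of $F'\otimes_FL$ has degree prime to $p$ over $L$, then
$[L:F]\ge pf$.
\end{lemma}

\proof
Let $F_f/F$ be the unramified extension of degree $f$. Denote by $\Gamma$ its Galois
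group and by $k_f$ its residue field. Let $\pi$ be a uniformizer of $F$. The group
$F_f^*$ is the product of $\pi^\Z$, the group of roots of unity of order prime to
$p$, and the group of $1$-units. Projecting to the last factor and sending $1+\pi a$
to the class of $a$, we obtain a $\Gamma$-equivariant surjection $F_f^*\to k_f$.

By the normal basis theorem, $k_f$ is a free $\F_p[\Gamma]$-module. So there is a
character $\psi:F_f^*\to\Z/p\Z$, with open kernel, whose $f$ conjugates under
$\Gamma$ are linearly independent. Let $F'/F_f$ be the cyclic extension of degree
$p$ attached to $\psi$ by local class field theory (\cite{Ser}, XIV.6). The
reciprocity map is $\Gamma$-equivariant. Hence any $r$ of the $f$ conjugates of $F'$
generate an extension of $F_f$ of degree $p^r$.

Let $L$ be as in the statement. We may embed $L$ in $\ol F$ so that $[LF':L]$ is
prime to $p$. Let $L_1:=LF_f$. The degree $[LF':L_1]$ divides both $p$ and
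$[LF':L]$, so that $F'\subseteq L_1$.

The extension $L_1/L$ is Galois, say of degree $r$, and its group injects into
$\Gamma$. Therefore $L_1$ contains $r$ distinct conjugates of $F'$. It follows that
$$[L:F]=\frac{[L_1:F_f]\,f}{r}\ \ge\ \frac{p^rf}{r}\ \ge\ pf.$$
\qed

\begin{theorem}\label{pairs}
Let $\delta\ge2$ be an integer, and let $\nu$ be a positive multiple of $\delta$.
Let $K$ be one of the following:
\begin{enumerate}[\rm (a)]
\item a number field;
\item a global function field whose characteristic divides $\delta$;
\item a local field whose residue characteristic divides $\delta$.
\end{enumerate}
Then there is a torsor $X/K$, of the form $\Pic^1_C$ for a curve $C/K$, such that
$$\per(X/K)=\delta(X/K)=\delta\qquad\text{and}\qquad\nu(X/K)=\nu.$$
\end{theorem}

\proof
In each case $K$ has a discrete valuation whose completion $F$ is a local field of
residue characteristic $p$ dividing $\delta$. Let $F'_1$ and $F'_2$ be extensions of
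$F$ of degrees $\nu$ and $\nu+\delta$, as in Lemma \ref{local}. By Krasner's Lemma,
there are separable extensions $K_i/K$ with $K_i\otimes_KF\simeq F_i'$.

Let $Z:=\Spec(K_1\times K_2)$, so that $\delta(Z/K)=\delta(Z_F/F)=\delta$. Let $X$
be given by \ref{universal} and \ref{jacobian}. Then
$$\delta=\per(X_F/F)\ \mid\ \per(X/K)\ \mid\ \delta(X/K)\ \mid\ \delta(Z/K)=\delta.$$
Since $K_1$ splits $X$, we also have $\nu(X/K)\le\nu$.

Let $P$ be any closed point of $X$, and let $L$ be a residue field of
$K(P)\otimes_KF$. Then $L$ splits $X$, so that $\delta(Z_L/L)=1$. In particular, for
$i=1$ or $i=2$, some factor of $F_i'\otimes_FL$ has degree prime to $p$ over $L$.
Lemma \ref{local} now gives $[K(P):K]\ge[L:F]\ge\nu$.
\qed

\begin{remark}
The condition on the residue characteristic in (c) cannot simply be dropped. Let
$F$ be a local field of odd residue characteristic, and let $X/F$ be a torsor of
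index $2$. We claim that $\nu(X/F)=2$.

Some splitting field $L$ of $X$ has degree congruent to $2$ modulo $4$. If its
residue degree is even, then $L$ contains the unramified quadratic extension of
$F$. Otherwise its ramification index is even, and $L$ contains a square root of a
uniformizer of its maximal unramified subfield $L_0$. Since $[L_0:F]$ is odd, this
uniformizer is a square times an element of $F$. In both cases $L$ contains a
quadratic extension $L_2$ of $F$, with $[L:L_2]$ odd. The index of $X_{L_2}$ is then
odd and divides $2$, so $L_2$ splits $X$.
\end{remark}

\end{section}

\begin{section}{The semigroup of degrees}

Recall that $\cS(X/K)$ is the set of the degrees of the non-zero effective
$0$-cycles on $X$. It is the semigroup generated by the degrees of the closed
points. Its least element is $\nu(X/K)$, and its greatest common divisor is
$\delta(X/K)$. Condition (M) was stated in the introduction.

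\begin{lemma}\label{young}
Let $S$ be closed under addition and satisfy {\rm (M)}, and let
$n_1,\dots,n_r\in S$. Let $F$ be a field of characteristic $0$. Let
$Z=Z_1\sqcup\dots\sqcup Z_r$ be finite \'etale over $F$, with $Z_i$ of degree
$n_i$. Assume that $G_F$ acts on the geometric points of $Z$ through the whole of
$\Gamma:=\mathfrak S_{n_1}\times\dots\times\mathfrak S_{n_r}$. If $L/F$ is finite and
$\delta(Z_L/L)=1$, then $[L:F]\in S$.
\end{lemma}

\proof
Let $H$ be the image of $G_L$ in $\Gamma$. Let $a_{i1},\dots,a_{is_i}$ be the sizes
of its orbits on the geometric points of $Z_i$. By hypothesis,
$\gcd_{i,j}(a_{ij})=1$. The group $H$ is contained in the subgroup
$\prod_{i,j}\mathfrak S_{a_{ij}}$ which stabilizes all these orbits. The index of
this subgroup in $\Gamma$ belongs to $S$ by (M). It divides $[\Gamma:H]$, and hence
$[L:F]$.
\qed

\begin{theorem}\label{semigroup}
Let $S$ be a non-empty set of positive integers, closed under addition. The
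following are equivalent.
\begin{enumerate}[\rm (a)]
\item $S=\cS(X/K)$ for a torsor $X$ over some field $K$ of characteristic $0$.
\item $S$ satisfies {\rm (M)}.
\item For every finitely generated field $K$ of positive transcendence degree over
$\Q$, there is a torsor $X/K$ with $\cS(X/K)=S$.
\item There is a torsor $X/\C(t)$, with a point over every completion of $\C(t)$,
such that $\cS(X/\C(t))=S$.
\end{enumerate}
\end{theorem}

\proof
It is clear that (c) and (d) each imply (a).

(a) $\Rightarrow$ (b). Let $n_i$ and $a_{ij}$ be as in (M). For each $i$, choose a
finite \'etale $K$-scheme $Z_i$ of degree $n_i$ with a morphism to $X$. Consider all
the ways of cutting, for every $i$, the set $Z_i(\ol K)$ into an ordered list of
subsets of sizes $a_{i1},\dots,a_{is_i}$. They form a finite $G_K$-set, and so define
a finite \'etale $K$-scheme $T$. The degree of $T$ is the product in (M).

Let $L$ be a residue field of $T$. Then $\bigsqcup_i(Z_i)_L$ has closed subschemes of
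all the degrees $a_{ij}$, so its index is $1$. By \ref{etale}, $L$ splits $X$. There
is thus a morphism $T\to X$, and the degree of $T$ belongs to $\cS(X/K)$.

\smallskip
Assume now that (b) holds. The semigroup $S$ is finitely generated. Fix generators
$n_1,\dots,n_r$, adding a redundant one if necessary so that $n_1\ge3$. Let $\Gamma$
be as in \ref{young}.

(b) $\Rightarrow$ (c). Choose a discrete valuation on $K$ whose residue field $k$ is
finitely generated over $\Q$, and let $F$ be the completion. By Hilbert's
irreducibility theorem, there are monic polynomials over $k$ of degrees
$n_1,\dots,n_r$ whose product is separable with Galois group $\Gamma$. Lift them to
monic polynomials over the valuation ring of $K$. They define a finite \'etale
$K$-scheme $Z=\bigsqcup_iZ_i$ such that $Z_F$ satisfies the hypothesis of
\ref{young}.

Let $X$ be given by Theorem \ref{universal}. The morphism $Z\to X$ shows that
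$S\subseteq\cS(X/K)$. Conversely, let $P$ be a closed point of $X$, and write
$K(P)\otimes_KF=\prod_wL_w$ as a product of fields. Each $L_w$ splits $X$, so that
$\delta(Z_{L_w}/L_w)=1$. Lemma \ref{young} gives $[L_w:F]\in S$. Hence
$[K(P):K]=\sum_w[L_w:F]\in S$.

(b) $\Rightarrow$ (d). Let $K:=\C(t)$. Choose simply branched covers
$\mathbb P^1_\C\to\mathbb P^1_\C$ of degrees $n_1,\dots,n_r$, with pairwise disjoint
branch loci. Let $Z_i$ be their generic fibers, and let $Z:=\bigsqcup_iZ_i$.

The Galois group of $Z$ is generated by its inertia subgroups. Each non-trivial one
is generated by a transposition in a single factor of $\Gamma$. A transitive group
generated by transpositions is the full symmetric group. So the Galois group of $Z$
is $\Gamma$.

Let $\delta:=\gcd(S)=\delta(Z/K)$. Choose $N$ such that $S$ contains every multiple
of $\delta$ larger than $N$, and let $X$ be given by Theorem \ref{universal-C}. As
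before, $S\subseteq\cS(X/K)$. Let $P$ be a closed point of $X$. Its degree is a
multiple of $\delta(X/K)=\delta$, so it belongs to $S$ if it exceeds $N$. If it is
at most $N$, then $Z_{K(P)}$ has index $1$, and the degree belongs to $S$ by
\ref{young}.

Finally, since $n_1\ge3$, every fiber of the first cover contains an unramified
point. Thus $Z_1$, and hence $X$, has a point over every completion of $K$.
\qed

\begin{example}
Let $\delta\ge2$ divide $\nu$, and let $S:=\{\nu,\nu+\delta,\nu+2\delta,\dots\}$.
Then $S$ satisfies (M). Indeed, write $\mu=\prod_i\mu_i$ for the product in (M).
Each $a_{ij}\mu_i/n_i$ is again a multinomial coefficient, so $\delta$ divides
$a_{ij}\mu$ for all $i,j$. Hence $\delta$ divides $\mu$. Since $\delta\ge2$, some
$n_i$ is cut into at least two parts, and then $\mu\ge\mu_i\ge n_i\ge\nu$.

So all the pairs $(\delta,\nu)$ of Theorem \ref{pairs} also occur over the fields in
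\ref{semigroup}(c), and for everywhere locally trivial torsors over $\C(t)$.
\end{example}

\begin{example}
The semigroup generated by $6$ and $16$ does not satisfy (M), since it does not
contain $6!/(3!\,3!)=20$. In characteristic $0$, a torsor with points of degrees $6$
and $16$ always carries an effective $0$-cycle of degree $20$.
\end{example}

\end{section}

\begin{section}{Torsors of dimension $2$ and $3$}

\begin{emp}\label{twist}
Both examples are obtained by twisting. Let $K$ have characteristic $0$, and let
$Y/K$ be a torsor under an abelian variety $A_0$. Let $\Gamma$ be a finite group
acting on the variety $Y$ over $K$. Each automorphism of $Y$ induces a group
automorphism of $A_0$, so $\Gamma$ also acts on $A_0$.

Let $\phi:G_K\to\Gamma$ be a continuous homomorphism. The twist $X$ of $Y$ by $\phi$
is a torsor under the twist of $A_0$. For any extension $L/K$,
$$X(L)=\{\,y\in Y(\ol L)\ \mid\ \phi(g)\cdot g(y)=y\ \text{ for all } g\in G_L\,\}.$$
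We will use two consequences of this description.
\begin{enumerate}[\rm (1)]
\item If $\phi(G_L)$ fixes a point of $Y(K)$, then $L$ splits $X$.
\item Let $\mathbb T$ be a $\Gamma$-set, and let $\lambda:Y(\ol L)\to\mathbb T$ be
$G_L$-invariant and $\Gamma$-equivariant. If $L$ splits $X$, then $\phi(G_L)$ has a
fixed point on $\mathbb T$.
\end{enumerate}
\end{emp}

The action in our first example is modeled on the crystallographic group $I2_13$.

\begin{theorem}\label{threefold}
There is a torsor $X$ under an abelian threefold over $\Q$ with $\delta(X/\Q)=2$ and
$\nu(X/\Q)=4$. The same values hold for $X_{\Q_2}/\Q_2$.
\end{theorem}

\proof
Let $E/\Q$ be the elliptic curve
$$y^2+xy-2y=x^3-2x^2,$$
of discriminant $2^4\cdot33$. The point $P:=(0,0)$ has order $4$, and $b:=2P=(2,0)$.
The reduction of $E$ at $2$ is split multiplicative, and $b$ reduces to the node.
Since $2b=0$, we find that $\lambda_E(b)=1/2$, with the notation of \ref{tate} for
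$F=\Q_2$.

Let $Y:=E^3/\langle(b,b,b)\rangle$. Consider the automorphisms of the variety $Y$
given by
\begin{align*}
\rho(x_1,x_2,x_3)&=(x_2,\,x_3,\,x_1), &
\sigma_1(x_1,x_2,x_3)&=(-x_1,\,b-x_2,\,x_3),\\
\sigma_2(x_1,x_2,x_3)&=(b-x_1,\,x_2,\,-x_3), &
\sigma_3(x_1,x_2,x_3)&=(x_1,\,-x_2,\,b-x_3).
\end{align*}
The $\sigma_i$ are involutions, and conjugation by $\rho$ permutes them cyclically.
On $E^3$ we have $\sigma_1\sigma_2(x)=\sigma_3(x)+(b,b,b)$, so that
$\sigma_1\sigma_2=\sigma_3$ on $Y$. Thus $V:=\{1,\sigma_1,\sigma_2,\sigma_3\}$ is a
Klein four-group, and $\Gamma:=\langle\rho,V\rangle$ is isomorphic to the
alternating group $\mathfrak A_4$.

The polynomial $T^4-2T^3+2T^2+2$ is Eisenstein at $2$, and its discriminant is
$56^2$. Its cubic resolvent is $U^3-2U^2-8U+8$. After the substitution $U=2U'$, this
becomes $8(U'^3-U'^2-2U'+1)$, and the last factor is irreducible modulo $2$. So the
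quartic has Galois group $\mathfrak A_4$ over both $\Q$ and $\Q_2$. We obtain
$\phi:G_\Q\to\Gamma$ whose restriction to $G_{\Q_2}$ is surjective. Let $X$ be the
twist of $Y$ by $\phi$.

The automorphism $\rho$ fixes $(0,0,0)$, and $\sigma_1$ fixes $(0,P,0)$. By
\ref{twist}(1), $X$ is split by a number field of degree $4$ and by one of degree
$6$.

We now show that no extension $L/\Q_2$ of degree at most $3$ splits $X$. For such an
$L$, the group $\phi(G_L)$ has index at most $3$ in $\mathfrak A_4$, so it contains
$V$. Applying $\lambda_E$ to each coordinate gives a map
$$Y(\ol\Q_2)\longrightarrow
\mathbb T:=(\Q/\Z)^3/\langle(\tfrac12,\tfrac12,\tfrac12)\rangle .$$
It is Galois-invariant. It is $\Gamma$-equivariant for the action on $\mathbb T$
given by the above formulas with $b$ replaced by $\frac12$. By \ref{twist}(2), it
suffices to show that $V$ has no fixed point on $\mathbb T$. For
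$\xi\in(\Q/\Z)^3$,
$$\sigma_1\xi-\xi=(-2\xi_1,\ \tfrac12-2\xi_2,\ 0),\qquad
\sigma_2\xi-\xi=(\tfrac12-2\xi_1,\ 0,\ -2\xi_3).$$
Each of these vectors has a zero coordinate, so it vanishes in $\mathbb T$ only if
it vanishes in $(\Q/\Z)^3$. A fixed point would thus satisfy both $2\xi_1=0$ and
$2\xi_1=\frac12$, which is impossible.

It follows that $\nu=4$ over both $\Q_2$ and $\Q$. The index divides $\gcd(4,6)=2$,
and it is not $1$ by \ref{basic}.
\qed

\medskip
In dimension $2$ we combine two obstructions. The valuation leaves a single cubic
extension that could split the torsor, and a norm condition in the residue field
excludes that extension.

\begin{theorem}\label{surface}
Let $K:=\Q((t))$. There is a torsor $X$ under an abelian surface over $K$ with
$\delta(X/K)=3$ and $\nu(X/K)=6$.
\end{theorem}

\proof
Let $E/K$ be the Tate curve with parameter $t^3$. We write its group law
multiplicatively. The point $b:=[t]$ has order $3$, and $\lambda_E(b)=1/3$. Let
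$$Y:=\{(x_0,x_1,x_2)\in E^3\ \mid\ x_0x_1x_2=[19]\}.$$
This is a torsor under the kernel of the product map $E^3\to E$, which is an abelian
surface. The group $\Gamma:=\Z/3\Z\times\mathfrak S_3$ acts on $Y$ by the rule
$$\bigl((j,s)\cdot x\bigr)_{s(i)}=b^jx_i .$$

Let $\zeta_9$ be a primitive ninth root of unity, and let
$$M:=\Q(\zeta_9,\sqrt[3]2),\qquad k_0:=\Q(\zeta_9+\zeta_9^{-1}),\qquad
k_1:=\Q(\sqrt[3]2).$$
Identify $\Gal(M/\Q)$ with $\Gamma$. The first factor is $\Gal(k_0/\Q)$. The second
acts on the three cube roots of $2$, numbered so that $\sqrt[3]2$ has index $0$. The
extension $M((t))/K$ defines a surjection $\phi:G_K\to\Gamma$. Let $X$ be the twist
of $Y$ by $\phi$.

The extension $M/\Q$ is unramified away from $2$, $3$ and $\infty$. We have
$19\equiv1\pmod 9$, and $2$ is not a cube modulo $19$ because
$2^6\equiv7\pmod{19}$. Hence every decomposition group at $19$ is equal to
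$\{0\}\times\mathfrak A_3$.

\smallskip
{\it An extension of degree $9$ splits $X$.} The transposition of the indices $1$
and $2$ fixes the point $([19],1,1)\in Y(K)$. By \ref{twist}(1), its fixed field
$k_0k_1((t))$ splits $X$.

\smallskip
{\it An extension of degree $6$ splits $X$.} Let $s$ be the $3$-cycle
$i\mapsto i+1$, let $h:=(1,s)\in\Gamma$, and let $M_1\subset M$ be the fixed field
of $h$. Then $[M_1:\Q]=6$, and $M/M_1$ is cyclic of degree $3$.

We claim that $19$ is a norm from $M$ to $M_1$. By the Hasse norm theorem, it
suffices to check this at each place of $M_1$.
\begin{itemize}
\item Above $2$ and $3$, the element $19$ is a cube, since it is one in $\Q_2$ and
in $\Q_3$.
\item The places above $19$ split in $M$, since $\langle h\rangle$ meets
$\{0\}\times\mathfrak A_3$ trivially.
\item At the other finite places, $19$ is a unit and $M/M_1$ is unramified.
\item The infinite places split in $M$, since $[M:M_1]$ is odd.
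\end{itemize}
So there is $u\in M$ with $u\,h(u)\,h^2(u)=19$. Set $x_i:=[t^ih^i(u)]$ for
$i=0,1,2$. Then $x_0x_1x_2=[19t^3]=[19]$. Moreover $x_{i+1}=b\,h(x_i)$ for all $i$
modulo $3$, because $[t^3]=1$. Thus $(x_0,x_1,x_2)$ is a point of $X$ over
$M_1((t))$.

\smallskip
{\it No extension of degree at most $3$ splits $X$.} Suppose that $[L:K]\le3$ and
that $x\in X(L)$. Let $H:=\phi(G_L)$. By \ref{twist}(2), $H$ fixes the image of $x$
in $(\Q/\Z)^3$ under $\lambda_E$. The element $(1,\mathrm{id})$ acts on $(\Q/\Z)^3$
as the translation by $(\frac13,\frac13,\frac13)$, so it does not belong to $H$.

Hence $H$ injects into $\mathfrak S_3$. Since $H$ has index at most $3$ in $\Gamma$,
it is the graph of a homomorphism $\mathfrak S_3\to\Z/3\Z$. Such a homomorphism is
trivial. Therefore $H=\{0\}\times\mathfrak S_3$ and $L=k_0((t))$.

The condition $x\in X(L)$ now says that $x_0$ is defined over $k_0k_1((t))$, and that
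$x_0,x_1,x_2$ are its conjugates over $L$. Write $x_0=[u']$ with
$u'\in k_0k_1((t))^*$. The norm of $u'$ to $L$ is then $19\,t^{3m}$ for some
$m\in\Z$. Comparing leading coefficients, we find that $19$ is a norm from $k_0k_1$
to $k_0$. But $19$ splits completely in $k_0$, and each prime above it is inert in
the cubic extension $k_0k_1/k_0$. At such a prime, every norm has valuation
divisible by $3$, whereas $19$ has valuation $1$. This is a contradiction.

\smallskip
The index of $X$ divides $\gcd(6,9)=3$, and it is not $1$ by \ref{basic}. So every
closed point has degree divisible by $3$, and the least degree is $6$.
\qed

\begin{remark}
The torsor in \ref{surface} and its points of degrees $6$ and $9$ are defined over a
finitely generated subfield $K_0$ of $\Q((t))$. A point of degree at most $3$ over
$K_0$ would give one over $\Q((t))$. So the example also exists over a finitely
generated field.

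Multiplying a torsor by an elliptic curve does not change its splitting fields.
Hence the question of Lang and Tate has a positive answer over all fields in
dimension $g\ge1$ if and only if $g=1$. Over $\Q$, the answer is negative for every
$g\ge3$.
\end{remark}

\end{section}

\end{document}
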